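\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\step}[1]{\par\smallskip\noindent\emph{(#1)}\par\nopagebreak\smallskip}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{$R$-equivalence and rational equivalence\\ on geometrically rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth projective geometrically rational surface $X$ is constructed for which the map
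$$X(K)/R\longrightarrow CH_0(X)$$
is not injective. The surface is a conic bundle with eight degenerate fibres. It exists over every finitely generated field $K$ of characteristic not $2$ that is neither finite nor global. Over $\Q(t,u)$ a single rational equivalence class contains infinitely many $R$-classes. It follows that a universal torsor over a geometrically rational surface can have a rational point without being retract rational, which gives a negative answer to a question of Colliot-Th\'el\`ene and Sansuc.
\end{abstract}

\section{Introduction.}

The subject of this paper is the comparison of two equivalence relations on the rational points of a smooth projective geometrically rational surface $X$ over a field $K$.

The first is Manin's $R$-equivalence \cite{Ma}, which identifies points joined by a chain of rational curves over $K$. The second is rational equivalence of zero-cycles. The first implies the second, so there is a map
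\begin{equation}\label{themap}
X(K)/R\longrightarrow CH_0(X).
\end{equation}
The problem is whether this map is always injective; see \cite{CTC}, \cite{CTS87} and the problem list \cite{CTlist}. Colliot-Th\'el\`ene and Coray \cite{CTC} proved injectivity for conic bundles over $\PP^1$ with at most five degenerate geometric fibres. Two other questions are tied to this problem. One asks whether $X(K)/R$ is finite when $K$ is finitely generated over $\Q$; the image of \eqref{themap} is finite in that case \cite{CT83}. The other, due to Colliot-Th\'el\`ene and Sansuc \cite{CTS87}, asks whether the universal torsors over $X$ that have a $K$-point are $K$-rational; this would imply injectivity. For Ch\^atelet surfaces in characteristic zero all three answers are positive \cite{CSS}.

The negative results that we know of concern varieties of higher dimension. Koll\'ar \cite{Ko} found unirational varieties over $\Q(t)$ with infinitely many $R$-classes. Recently Fiammengo and L\"uders \cite{FL} found rationally connected complex varieties of dimensions four and seven that are universally $CH_0$-trivial but not universally $R$-trivial. They also report an independent example of Ottem.

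\medskip
We consider the conic bundles
\begin{equation}\label{surface}
y^2=f(x)\,w^2+t\,\bigl(f(x)-u\bigr)\,z^2
\end{equation}
over the $x$-line, where $f$ is a quartic polynomial, and obtain a negative answer to all three questions.

\begin{thmA}
Let $K$ be a field with a valuation whose residue characteristic is not $2$ and whose value group $\Gamma$ satisfies $|\Gamma/2\Gamma|\geq4$. Then some smooth projective geometrically rational surface $X$ over $K$, of the form \eqref{surface}, has two $K$-points $P$, $Q$ that are rationally equivalent but not $R$-equivalent.

Every finitely generated field of characteristic not $2$ that is neither finite nor global has such a valuation.
\end{thmA}

For example, over $\Q(t)$ one can take $f=x^4+2x^2+x+1$ and $u=3$.

\begin{thmB}
Let $k$ be a field of characteristic zero, let $K$ be a field with $k(t,u)\subset K\subset k((t))((u))$, and let $X$ be the surface \eqref{surface} with $f=x^4+2x^2+x+1$. Then the map \eqref{themap} has an infinite fibre. If $k=\CC$, it has an uncountable fibre. In particular, $X(K)/R$ is infinite for $K=\Q(t,u)$.
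\end{thmB}

\begin{thmC}
For the surface $X$ and the point $P$ constructed in Theorem A, the universal torsor over $X$ with a $K$-point above $P$ is not retract rational over $K$. Hence it is neither rational nor stably rational.
\end{thmC}

All three results rest on the following statement. The word ``admissible'' is explained in Definition \ref{def_adm}.

\begin{thmD}
Let $(f,t,u)$ be an admissible triple over a valued field $K$ with residue field $k$, and let $X$ be the surface \eqref{surface}. Then the map $\rho\colon X(K)\to\PP^1(k)$ that reduces the coordinate $x$ is constant on $R$-classes.
\end{thmD}

The reason is as follows. Along a rational curve on $X$ the functions $f(x)$ and $f(x)-u$ are, up to constants, norms from the extensions obtained by adjoining $\sqrt{-tu}$ and $\sqrt u$. A Gauss valuation on the curve can absorb the ramification of one of these extensions, but not of both. The remaining one forces the reduction of the curve to lift to a curve of genus one, after extracting a square root of the parameter. That curve is an obstacle for rational curves, while its group law still gives relations between zero-cycles.

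Separating $R$-classes by specialization is the method of \cite{Ko}. Forcing points of a fibration to lift to a double cover of the base goes back to the work of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer on double fibres \cite{CSkS}. A family of obstructions, of which a different one applies at each place, is also used in \cite{FL}. Our method does not decide the questions over local or global fields, or for del Pezzo surfaces.

The text is arranged as follows. Section \ref{sec_def} defines the surfaces. The two norm equations are derived in Section \ref{sec_norm}, and they are used in Section \ref{sec_rig} to prove Theorem D. Section \ref{sec_cyc} gives the relations between zero-cycles. Theorems A, B and C are deduced in Section \ref{sec_main}.

\section{The surfaces $X(f,t,u)$}\label{sec_def}

This section fixes the notation and records the elementary geometry of the surfaces.

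\begin{definition}[$R$-equivalence]
Let $X$ be a proper $K$-variety. Two points of $X(K)$ are \emph{directly linked} if both lie in $\varphi(\PP^1(K))$ for some $K$-morphism $\varphi\colon\PP^1_K\to X$. The equivalence relation generated by direct linkage is called \emph{$R$-equivalence}.
\end{definition}

Valuations are Krull valuations of arbitrary rank, written additively. For a valued field $(K,v)$ we write $\Gamma=v(K^*)$ for the value group, $\cO$ for the valuation ring and $k$ for the residue field. A bar denotes reduction. We always assume $\operatorname{char}k\neq2$.

\begin{definition}[Admissible triples]\label{def_adm}
A triple $(f,t,u)$ with $f\in\cO[x]$ and $t,u\in K^*$ is \emph{admissible} if
\begin{itemize}
\item[1)] $f$ is monic of degree $4$ and $\bar f\in k[x]$ is separable;
\item[2)] $v(t)$ and $v(u)$ are linearly independent in the $\Z/2$-vector space $\Gamma/2\Gamma$;
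\item[3)] $v(u)>0$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem_adm}
Elements $t,u$ satisfying 2) and 3) exist whenever $|\Gamma/2\Gamma|\geq4$, since $u$ may be replaced by $u^{-1}$. By 2), the values $v(-tu)$ and $v(u)$ are also independent in $\Gamma/2\Gamma$. In particular, $-tu$ and $u$ are not squares in $K$. By 3), the polynomials $f$ and $f-u$ have the same reduction.
\end{remark}

\begin{definition}[The surface $X(f,t,u)$]\label{def_X}
Let $(f,t,u)$ be admissible, and put $f^*(x')=x'^4f(1/x')$. The surface $X=X(f,t,u)$ is glued from the two hypersurfaces in $\A^1\times\PP^2$
\begin{align*}
y^2&=f(x)\,w^2+t\,\bigl(f(x)-u\bigr)\,z^2,\\
y'^2&=f^*(x')\,w^2+t\,\bigl(f^*(x')-ux'^4\bigr)\,z^2
\end{align*}
by means of $x'=1/x$, $y'=y/x^2$. The coordinate $x$ defines a morphism $\pi\colon X\to\PP^1_K$. The \emph{reduction map} is the composition
$$\rho\colon X(K)\xrightarrow{\ \pi\ }\PP^1(K)=\PP^1(\cO)\longrightarrow\PP^1(k).$$
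\end{definition}

\begin{remark}\label{rem_geom}
The surface $X$ is closed in a $\PP^2$-bundle over $\PP^1$, so it is projective. The polynomials $f$ and $f-u$ are coprime. Both are separable, because their discriminants are units of $\cO$. The fibre over $\infty$ is the smooth conic $y'^2=w^2+tz^2$. So $\pi$ has exactly eight degenerate geometric fibres, and each is a pair of distinct lines. At the singular point of such a fibre the $x$-derivative of the equation is a nonzero multiple of $f'(x)\neq0$. Hence $X$ is smooth. It is geometrically rational by Tsen's theorem.
\end{remark}

\begin{definition}[The curve $E$]\label{def_E}
Let $E\subset X$ be the curve $z=0$. On it $w\neq0$, and we normalize $w=1$. Thus $E$ is the smooth projective curve of genus one with affine equation $y^2=f(x)$. Over $x=\infty$ it has two $K$-points $\infty_\pm$, given by $y'=\pm1$. We regard $E$ as an elliptic curve with origin $\infty_+$.
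\end{definition}

In Sections \ref{sec_norm}--\ref{sec_cyc} an admissible triple is fixed and $X=X(f,t,u)$.

\section{Norm equations on rational curves}\label{sec_norm}

Here we show that each of the two groups of degenerate fibres imposes its own condition on a rational curve in $X$. Let $\lambda$ be a coordinate on $\PP^1_K$. For a non-square $a\in K^*$ put
$$N(a)=\{A^2-aB^2 : A,B\in K(\lambda),\ (A,B)\neq(0,0)\}.$$
This is the group of norms from $K(\sqrt a)(\lambda)^*$ to $K(\lambda)^*$. It contains all nonzero squares.

\begin{theorem}\label{th_norm}
Let $\varphi\colon\PP^1_K\to X$ be a morphism such that $\xi=\pi\circ\varphi\in K(\lambda)$ is not constant. Then
$$f(\xi)\in K^*\cdot N(-tu),\qquad f(\xi)-u\in K^*\cdot N(u).$$
\end{theorem}

The following classical lemma reduces the theorem to a local check.

\begin{lemma}\label{lem_norm}
Let $a\in K^*$ be a non-square and let $g\in K(\lambda)^*$. Suppose that $a$ is a square in $K[\lambda]/(m)$ for every monic irreducible $m\in K[\lambda]$ with $\ord_m g$ odd. Then $g\in K^*\cdot N(a)$.
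\end{lemma}

\begin{proof}
Up to a constant and a square, $g$ is the product of the polynomials $m$ with $\ord_m g$ odd. So it suffices to show that each of them lies in $N(a)$. Let $L=K[\lambda]/(m)$, and let $\theta\in L$ be the class of the variable. By assumption $L$ contains a subfield $M\simeq K(\sqrt a)$. By transitivity of norms,
$$m(\lambda)=N_{L/K}(\lambda-\theta)=N_{M/K}\bigl(N_{L/M}(\lambda-\theta)\bigr)\in N(a).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_norm}]
Put $g_1=f(\xi)$ and $g_2=f(\xi)-u$. The morphism $\varphi$ gives a nonzero triple $(w,y,z)\in K(\lambda)^3$ with
$$y^2=g_1w^2+tg_2z^2.$$
Let $m\in K[\lambda]$ be monic and irreducible. If $\ord_m\xi<0$, then $\ord_mg_1=\ord_mg_2=4\ord_m\xi$ is even. So whenever $\ord_m g_i$ is odd, it is positive.

\step{Zeros of $g_1$}
Let $\ord_mg_1$ be odd. Then $tg_2\equiv-tu \pmod m$. Suppose that $-tu$ is not a square modulo $m$. Then the binary form $y^2-tg_2z^2$ is anisotropic modulo $m$, so its value at any $(y,z)\neq(0,0)$ is nonzero and has even order. On the other hand, $g_1w^2$ is zero or has odd order. Hence $y=z=0$, and then $w=0$, a contradiction. So $-tu$ is a square modulo $m$.

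\step{Zeros of $g_2$}
Let $\ord_mg_2$ be odd. Then $g_1\equiv u\pmod m$. The same argument, applied to $y^2-g_1w^2=tg_2z^2$, shows that $u$ is a square modulo $m$.

Both assertions now follow from Lemma \ref{lem_norm}.
\end{proof}

\section{Rigidity of the reduction}\label{sec_rig}

We now use the two norm equations to prove Theorem D. The main step is a statement about rational functions of one variable.

\begin{theorem}\label{th_rig}
Let $\xi\in K(\lambda)$ be a non-constant function such that
$$f(\xi)\in K^*\cdot N(-tu),\qquad f(\xi)-u\in K^*\cdot N(u).$$
Then all points of $\xi(\PP^1(K))$ have the same reduction in $\PP^1(k)$.
\end{theorem}

\begin{remark}
Theorem D follows from Theorems \ref{th_norm} and \ref{th_rig}. Indeed, let $\varphi\colon\PP^1_K\to X$ be a morphism. If $\pi\circ\varphi$ is constant, then $\rho$ is obviously constant on $\varphi(\PP^1(K))$. Otherwise the two theorems give the same conclusion. So $\rho$ takes equal values at directly linked points, and therefore at $R$-equivalent points.
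\end{remark}

The proof needs a definition and two lemmas. Write $\Gamma_\Q=\Gamma\otimes\Q$. This is a divisible ordered group containing $\Gamma$.

\begin{definition}[Gauss valuations]
For $\gamma\in\Gamma_\Q$ let $v_\gamma$ be the valuation on $K(\lambda)$ given on polynomials by
$$v_\gamma\Bigl(\sum_n c_n\lambda^n\Bigr)=\min_n\,\bigl(v(c_n)+n\gamma\bigr);$$
see \cite[Theorem 2.2.1]{EP}. It extends $v$, and its value group is $\Gamma_\gamma=\Gamma+\Z\gamma$. Let $e\geq1$ be the least integer with $e\gamma\in\Gamma$. Choose $b\in K^*$ with $v(b)=e\gamma$, and let $s$ be the residue of the $v_\gamma$-unit $\lambda^e/b$.
\end{definition}

A monomial $c\lambda^n$, with $c\in K^*$ and $n\in\Z$, can have value $0$ only if $e$ divides $n$. In that case $c\lambda^n=(cb^{n/e})(\lambda^e/b)^{n/e}$, so
\begin{equation}\label{monomial}
\overline{c\lambda^n}\in k^*\cdot s^{n/e}.
\end{equation}

\begin{lemma}\label{lem_gauss}
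Let $\gamma\in\Gamma_\Q$.
\begin{itemize}
\item[a)] The element $s$ is transcendental over $k$, and the residue field of $v_\gamma$ is $k(s)$.
\item[b)] The group $(\Gamma\cap2\Gamma_\gamma)/2\Gamma$ has at most two elements.
\item[c)] Let $a\in K^*$ with $v(a)\notin2\Gamma_\gamma$, and let $g\in K^*\cdot N(a)$ be a $v_\gamma$-unit. Then $\bar g\in k^*\cdot s^{\Z}\cdot k(s)^{*2}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) A polynomial in $\lambda^e/b$ with coefficients in $\cO$, at least one of which is a unit, has value $0$. So $s$ is transcendental over $k$. Write a $v_\gamma$-unit as a quotient of two polynomials, and divide both by a monomial of their common value. It becomes a quotient of two Laurent polynomials of value $0$. By \eqref{monomial} their residues lie in $k[s,s^{-1}]$.

b) An element of $\Gamma\cap2\Gamma_\gamma$ has the form $2\delta+2n\gamma$ with $\delta\in\Gamma$ and $2n\gamma\in\Gamma$. Hence the group in question is a quotient of the cyclic group $\{n\in\Z: 2n\gamma\in\Gamma\}$. It is also killed by $2$.

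c) Write $g=cA^2-caB^2$ with $c\in K^*$. Since $v(a)\notin2\Gamma_\gamma$, the two summands have different values. So one of them is a unit with the same residue as $g$. It has the form $c'C^2$ with $c'\in K^*$ and $C\in K(\lambda)^*$. Write $C=MU$, where $M$ is a monomial and $U$ is a $v_\gamma$-unit. Then $c'M^2$ is a monomial of value $0$, and $\bar g=\overline{c'M^2}\cdot\bar U^2$. Now apply \eqref{monomial}.
\end{proof}

\begin{lemma}\label{lem_choice}
Let $\xi\in K(\lambda)$ be such that $\xi(0)$ and $\xi(\infty)$ have different reductions in $\PP^1(k)$. Then there is $\gamma\in\Gamma_\Q$ such that $\xi$ is a $v_\gamma$-unit and $\bar\xi\in k(s)\setminus k$.
\end{lemma}

\begin{proof}
We normalize $\xi$ and then read off $\gamma$ from its coefficients.

\step{Normalization}
Represent $\xi(0)$ and $\xi(\infty)$ by vectors in $\cO^2$ with nonzero reductions. These reductions are not proportional, so the vectors form a basis of $\cO^2$. Hence there is a fractional linear transformation $\sigma\in GL_2(\cO)$ such that $\eta=\sigma(\xi)$ satisfies $\eta(0)=0$ and $\eta(\infty)=\infty$.

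It suffices to prove the lemma for $\eta$. Indeed, suppose that $\eta$ is a $v_\gamma$-unit with $\bar\eta\notin k$. Then the numerator and the denominator of $\xi=\sigma^{-1}(\eta)$ are units, and $\bar\xi=\bar\sigma^{-1}(\bar\eta)\notin k$.

Write $\eta=G/H$ with coprime polynomials $G=\sum G_i\lambda^i$ and $H=\sum H_j\lambda^j$. Then
$$G_0=0,\qquad H_0\neq0,\qquad \deg G>\deg H.$$
Below, $i$ runs over the indices with $G_i\neq0$, and $j$ over those with $H_j\neq0$.

\step{Choice of $\gamma$}
For each $i$ put
$$I_i=\{\gamma\in\Gamma_\Q :\ v(G_i)+i\gamma\leq v(H_j)+j\gamma\ \text{ for all } j\}.$$
The union of the sets $I_i$ is the set of all $\gamma$ with $v_\gamma(G)\leq v_\gamma(H)$. The inequalities with $j<i$ are upper bounds for $\gamma$, and there is at least one of them, namely $j=0$. The other inequalities are lower bounds or do not involve $\gamma$. So a non-empty $I_i$ has a largest element, which is the smallest of these upper bounds. At that element the inequality is an equality for some $j<i$. For $i=\deg G$ all the inequalities are upper bounds, so this $I_i$ is not empty. Let $\gamma$ be the largest element of $\bigcup_iI_i$.

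\step{The residue is not constant}
Let $i$ be the smallest index with $v(G_i)+i\gamma=v_\gamma(G)$. Since $v_\gamma(G)\leq v_\gamma(H)$, we have $\gamma\in I_i$. So $\gamma$ is the largest element of $I_i$, and there is $j<i$ with
$$v(H_j)+j\gamma=v(G_i)+i\gamma=v_\gamma(G).$$
It follows that $v_\gamma(H)=v_\gamma(G)$, so $\eta$ is a unit. Divide $G$ and $H$ by $H_j\lambda^j$. By \eqref{monomial} and the minimality of $i$, the residue of $G/(H_j\lambda^j)$ is a nonzero polynomial in $s$ without constant term. The residue of $H/(H_j\lambda^j)$ is a Laurent polynomial in $s$ with constant term $1$. Their quotient $\bar\eta$ therefore does not lie in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_rig}]
Suppose that the values of $\xi$ at two points of $\PP^1(K)$ have different reductions. The groups $N(a)$ are stable under the $K$-automorphisms of $K(\lambda)$, so we may assume that these points are $0$ and $\infty$. Take $\gamma$ as in Lemma \ref{lem_choice}. The residue $\bar\xi$ is transcendental over $k$, and $v(u)>0$. So $f(\xi)$ and $f(\xi)-u$ are $v_\gamma$-units with the same residue $\bar f(\bar\xi)$.

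The values $v(-tu)$ and $v(u)$ are independent in $\Gamma/2\Gamma$. By Lemma \ref{lem_gauss}\,b), at least one of them does not lie in $2\Gamma_\gamma$. Apply Lemma \ref{lem_gauss}\,c) to $f(\xi)$ in the first case and to $f(\xi)-u$ in the second. In both cases
$$\bar f(\bar\xi)\in k^*\cdot s^{\Z}\cdot k(s)^{*2}.$$

Let $k'$ be an algebraic closure of $k$, and let $r^2=s$. Then $\bar f(\bar\xi)$ is a square in the rational function field $k'(r)$. Since $\bar\xi$ is transcendental over $k'$, the field $k'(r)$ contains a copy of the function field of the curve $y^2=\bar f(x)$ over $k'$. This curve has genus one, because $\bar f$ is a separable quartic and $\operatorname{char}k\neq2$. This contradicts L\"uroth's theorem.
\end{proof}

\section{Relations between zero-cycles}\label{sec_cyc}

The map $\rho$ separates many points of the curve $E$. In this section we show that rational equivalence on $X$ identifies many of them.

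\begin{theorem}\label{th_cyc}
All points of the subgroup $2E(K)\subset E(K)$ have the same class in $CH_0(X)$.
\end{theorem}

\begin{proof}
Define $\psi\colon E(K)\to CH_0(X)$ by $\psi(T)=[T]-[\infty_+]$. This is a homomorphism: it is the composition of the isomorphism $E(K)\simeq\operatorname{Pic}^0(E)$ with the push-forward along $E\subset X$.

Let $\iota$ be the involution $y\mapsto-y$ of $E$. We claim that $\psi(\iota T)=\psi(T)$ for all $T\in E(K)$. If $T$ lies over a root of $f$, then $\iota T=T$. The point $T$ cannot lie over a root of $f-u$, since $u$ is not a square in $K$. In all other cases $T$ and $\iota T$ lie on the same smooth fibre of $\pi$. This fibre is a conic with a $K$-point, so it is isomorphic to $\PP^1_K$. The claim follows. Taking $T=\infty_+$ gives $\psi(\infty_-)=0$.

The divisors $[T]+[\iota T]$ and $[\infty_+]+[\infty_-]$ are fibres of $x\colon E\to\PP^1$, so they are linearly equivalent. Hence
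$$\psi(2T)=\psi(T)+\psi(\iota T)=\psi(\infty_-)=0.\qedhere$$
\end{proof}

It remains to find quartics for which $2E(K)$ has points with different reductions. For an integer $c$ put
$$f_c(x)=(x^2+1)^2+cx.$$
The discriminant of $f_c$ is $c^2(256-27c^2)$. It equals the prime $229$ for $c=1$, and $2^4\cdot37$ for $c=2$.

\begin{lemma}\label{lem_quartic}
Suppose that $f=f_c$, and let $P\in E(K)$ be the point $x=0$, $y=1$.
\begin{itemize}
\item[a)] In the group $E(K)$ we have $P=2\cdot\infty_-$.
\item[b)] If $c=1$ and $\operatorname{char}K=0$, then $P$ has infinite order.
\end{itemize}
\end{lemma}

\begin{proof}
a) Since $f$ is separable, $c\neq0$ in $K$. On $E$ we have
\begin{equation}\label{factor}
(y-x^2-1)(y+x^2+1)=cx.
\end{equation}
So the only zero of $y-x^2-1$ on the affine part of $E$ is $P$. It is simple, because $x$ is a local parameter at $P$ and the second factor is a unit there. At $\infty_-$ the function $y-x^2-1$ has a double pole. Its divisor has degree zero, so it equals $[P]+[\infty_+]-2[\infty_-]$. This proves a).

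b) Put $x_1=2(y+x^2+1)$ and $y_1=2xx_1+1$. Equation \eqref{factor} with $c=1$ reads $x_1^2-4(x^2+1)x_1=4x$. Therefore
$$y_1^2=x_1(4x^2x_1+4x)+1=x_1^3-4x_1^2+1.$$
The map $(x,y)\mapsto(x_1,y_1)$ is birational and sends $\infty_+$ to the point at infinity. So it is an isomorphism of elliptic curves, defined over $\Q$. It sends $P$ to $(4,1)$. The tangent at this point has slope $8$, which gives $2P=(60,-449)$. By the Nagell--Lutz theorem, the coordinate $y_1$ of a nonzero rational torsion point is either zero or an integer dividing the discriminant $229$ of the cubic. So $2P$ is not a torsion point.
\end{proof}

\section{The counterexamples}\label{sec_main}

We now combine Theorem D with Theorem \ref{th_cyc}.

\begin{proof}[Proof of Theorem A]
Choose $t$ and $u$ as in Remark \ref{rem_adm}. Take $f=f_1$ if $\operatorname{char}k\neq229$, and $f=f_2$ otherwise. The discriminant of $f$ is a unit, so $(f,t,u)$ is admissible. By Remark \ref{rem_geom}, the surface $X=X(f,t,u)$ is smooth, projective and geometrically rational.

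Let $P$ be the point of Lemma \ref{lem_quartic}, and let $Q=\infty_+$. Both lie in $2E(K)$, so they are rationally equivalent on $X$ by Theorem \ref{th_cyc}. But $\rho(P)=0$ and $\rho(Q)=\infty$. By Theorem D they are not $R$-equivalent.

Now let $K$ be a finitely generated field of characteristic not $2$ that is neither finite nor global. Then $K$ is a finite extension of a field $K_0$, where $K_0=\Q(t_1,\dots,t_{d-1})$ or $K_0=\mathbb F_p(t_1,\dots,t_d)$ with $d\geq2$. Compose the $t_i$-adic valuations and, in the first case, the $3$-adic valuation of $\Q$. This gives a valuation on $K_0$ with value group $\Z^d$ and odd residue characteristic. Extend it to $K$. The new value group $\Gamma$ is torsion-free and contains $\Z^d$ with finite index. So $\Gamma\simeq\Z^d$ and $|\Gamma/2\Gamma|\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Restrict to $K$ the standard valuation of rank two on $k((t))((u))$. It is trivial on $k$, its residue field is $k$, and $v(t)$, $v(u)$ are positive and form a basis of the value group. So $(f_1,t,u)$ is admissible.

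The curve $E$ is defined over $\Q$. On $E(k)$ the map $\rho$ is just the coordinate $x$, so its fibres there have at most two points. By Theorem D, each $R$-class of $X(K)$ contains at most two points of $E(k)$. By Theorem \ref{th_cyc}, all points of $2E(k)$ have the same class in $CH_0(X)$. The group $2E(k)$ is infinite by Lemma \ref{lem_quartic}. For $k=\CC$ it equals $E(\CC)$, which is uncountable.
\end{proof}

For Theorem C we recall a definition and two facts. A variety is \emph{retract rational} if it has a dense open subset $U$ whose identity map factors through an open subset of an affine space. Let $X$ be a smooth projective geometrically rational $K$-variety.
\begin{itemize}
\item[1)] For each $P\in X(K)$ there is a universal torsor over $X$ whose fibre at $P$ is trivial, and it is unique up to isomorphism. It is a torsor under the torus dual to the geometric Picard group \cite[\S2]{CTS87}.
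\item[2)] Let $\cT\to X$ be a torsor under a $K$-torus $S$. The class in $H^1(K,S)$ of the fibre over a point of $X(K)$ depends only on the class of that point in $CH_0(X)$ \cite[Proposition 12]{CTS77}.
\end{itemize}

\begin{proof}[Proof of Theorem C]
Let $X$, $P$, $Q$ be as in the proof of Theorem A. We prove the assertion for any torsor $\cT\to X$ under a $K$-torus that has a $K$-point $\tilde P$ above $P$. By 2) it also has a $K$-point $\tilde Q$ above $Q$. The variety $\cT$ is smooth and geometrically integral. Suppose that it is retract rational. Then there are a dense open $U\subset\cT$, an open $V\subset\A^n_K$, and morphisms $\alpha\colon U\to V$ and $\beta\colon V\to U$ with $\beta\circ\alpha=\mathrm{id}_U$.

\step{Moving the points into $U$}
The completed local ring of $\cT$ at $\tilde P$ is a power series ring $K[[z_1,\dots,z_d]]$. Choose a nonzero function $h$, regular near $\tilde P$, that vanishes on $\cT\setminus U$. The field $K$ is infinite. So there is $(c_1,\dots,c_d)\in K^d$ at which the lowest homogeneous part of $h$ does not vanish. The substitution $z_i=c_i\tau$ defines a point of $\cT(K[[\tau]])$. It reduces to $\tilde P$ modulo $\tau$, and its generic point $\tilde P'$ lies in $U(K')$, where $K'=K((\tau))$. Define $\tilde Q'\in U(K')$ in the same way. Let $P',Q'\in X(K')$ be the images of these two points.

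\step{The points $P'$ and $Q'$ are directly linked}
A line through $\alpha(\tilde P')$ and $\alpha(\tilde Q')$ meets $V_{K'}$ in an open subset containing both points. Map this subset to $X_{K'}$ by $\beta$ followed by $\cT\to X$. Since $X$ is proper, the map extends to a morphism $\PP^1_{K'}\to X_{K'}$, which links $P'$ and $Q'$.

\step{Their reductions differ}
Compose the $\tau$-adic valuation of $K'$ with $v$. The resulting valuation extends $v$ and has value group $\Z\times\Gamma$ and residue field $k$. So $(f,t,u)$ is admissible over $K'$. Reduction for this valuation is reduction modulo $\tau$ followed by reduction for $v$. Hence $\rho(P')=\rho(P)=0$ and $\rho(Q')=\rho(Q)=\infty$. This contradicts Theorem D over $K'$.
\end{proof}

\end{document}
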